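\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lm}{Lemma}
\newtheorem{Rm}{Remark}

\begin{document}

\begin{center}
\large{\bf Survival among Random Obstacles\\
for a L\'evy Process with Heavy Tails}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip1cm

\begin{abstract}

We consider a symmetric L\'evy process on $\mathbb{R}^d$, or a random walk on $\mathbb{Z}^d$, whose jump density decays as $|y|^{-d-\alpha}$ for some $\alpha>0$. It is killed by a random potential with finite range of dependence, such as Poissonian or Bernoulli obstacles. Let $p=d/(d+\alpha)$. We prove that the quenched survival probability at time $t$ equals almost surely, up to a power of $t$, the annealed survival probability at time $pt$ raised to the power $1/p$. For a stable process among Poissonian obstacles this gives the exact quenched constant, for which only non-matching bounds were available. We then show that, after a deterministic normalization, the survival probability itself converges in distribution to the product of the quenched mean lifetime and an independent $p$-stable variable. A surviving path makes one giant jump and chooses among remote islands with Poisson--Dirichlet weights. The proofs rest on a convolution formula and on a principle of a single big jump for Feynman--Kac semigroups.

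\vskip0.5cm {\it Keywords and phrases}: random obstacles, parabolic Anderson model, random catalysts, heavy tails, quenched asymptotics, stable law, Poisson--Dirichlet distribution.

\vskip0.5cm 2020 {\it AMS classification}: 60K37, 60G51, 60F05, 60H25.

\end{abstract}

\section{Introduction}

The survival of a particle moving among random obstacles is a basic problem of the theory of random media (see the monographs \cite{Konig} and \cite{Sznitman}). One distinguishes the \emph{quenched} survival probability $U(t)$, computed for fixed obstacles, from its average $\overline{U}(t)$ over the obstacles, called \emph{annealed}. For Brownian motion among Poissonian obstacles, $-\ln\overline{U}(t)$ is asymptotic to a multiple of $t^{d/(d+2)}$ by \cite{DV}, whereas $-\ln U(t)$ is asymptotic to a multiple of $t(\ln t)^{-2/d}$, see \cite{Sznitman}. Lattice counterparts are given in \cite{Antal} and \cite{BK}. In dimension $d\geq2$, a simple random walk conditioned to survive is confined to a single island determined by the obstacles \cite{DX}.

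The same quantity governs \emph{catalytic branching random walks}. Place catalysts at the sites of $\mathbb{Z}^d$ independently, and let a particle at a catalyst split in two at rate $\beta$. Given the catalysts, the mean population size is $e^{\beta t}U(t)$, where the killing rate is $\beta$ at every site without a catalyst.

For jumps with polynomial tails the annealed problem was solved long ago, since \cite{DV} covers stable processes. The quenched problem was studied by Kaleta and Pietruska-Pa\l uba \cite{KPP} and then by Chen and Wang \cite{CW}. For the $\alpha$-stable process they showed that $-\ln U(t)$ has order $t^{d/(d+\alpha)}$, the same as in the annealed case. They identified the limiting constant for lighter tails, but for polynomial tails their upper and lower constants differ. To our knowledge, even the existence of the limit has remained open. Logarithmic asymptotics for long jumps in a different regime, that of an unbounded Weibull creation rate, were obtained in \cite{MZ}.

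We prove that the limit exists and compute it. This follows from a relation between $\ln U$ and $\ln\overline{U}$ whose error is only $O(\ln t)$. We also go beyond the logarithmic scale and find the limit law of $U(t)$ itself, together with the law by which a surviving path chooses its island. Stable limits were previously obtained for spatial averages in the nearest-neighbour parabolic Anderson model, under regularity assumptions on the upper tail of the potential \cite{GS}; see also \cite{BMR}. Here they arise for a fixed starting point, and no regularity of the eigenvalue distribution is needed.

Part of our motivation comes from the paper of Bulinskaya \cite{Bul} on the maximum of a branching random walk with finitely many catalysts and regularly varying jumps. There a remote event enters an equation of convolution type through a single big jump, and the evolution near the origin contributes a factor given by a Laplace transform. A similar structure appears here, with a remote favourable island as the target. The main difficulty is that the principle of a single big jump, which in \cite{Bul} concerns the free walk, is now needed for a killed process on an event of very small probability. We prove it in Lemmas~\ref{L:powers} and \ref{L:paths}. The first of these is a polynomial form of Jaffard's theorem \cite{Jaffard}. Results of this kind for matrices are known \cite{GK,SS}, and our proof uses the truncation of jumps familiar from heat kernel estimates \cite{BGK}. The localization of eigenvalues in boxes is standard (see, e.g., \cite{BK}). The stable law appears by the mechanism of the LePage series \cite{LWZ}.

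Section~\ref{s:main} describes the model and states three theorems. They are proved in Section~\ref{s:proof} by means of ten lemmas.

\section{Main Results}\label{s:main}

Let $\mathcal{X}$ be $\mathbb{R}^d$ or $\mathbb{Z}^d$, $d\geq1$. We write $dx$ for the Lebesgue or the counting measure, respectively, and $|D|$ for the measure of a set $D$. Densities refer to this measure. Cubes are closed unless stated otherwise, and are intersected with $\mathcal{X}$.

The particle moves as a L\'evy process $X=X^0+X^1$ on $\mathcal{X}$ with independent summands. The process $X^0$ is symmetric, has bounded jumps, and $X^0_{1/2}$ has a bounded density. The process $X^1$ is compound Poisson with jump intensity $J(y)\,dy$, where $J$ is bounded and even and
\begin{equation}\label{tails}
J(y)\sim\kappa|y|^{-d-\alpha},\quad|y|\to\infty,
\end{equation}
for some $\kappa,\alpha\in(0,\infty)$. The isotropic $\alpha$-stable process, $0<\alpha<2$, is of this form. So is every symmetric continuous-time random walk on $\mathbb{Z}^d$ whose jump rates satisfy (\ref{tails}). The symbols ${\sf P}_x$ and ${\sf E}_x$ refer to the particle started at $x$.

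The medium is a measurable stationary random field $V:\mathcal{X}\to[0,\infty]$, independent of $X$, with law $\mathbb{P}$ and expectation $\mathbb{E}$. We assume that, for some integer $R\geq1$, the restrictions of $V$ to any two sets at distance greater than $R$ are independent. We also assume that, for some constant $C$,
\begin{equation}\label{medium}
\mathbb{P}(V(0)>0)>0,\qquad\mathbb{P}\left(V=0\mbox{ on }[-r,r]^d\right)\geq e^{-Cr^d},\quad r\geq1.
\end{equation}
One example is an i.i.d.\ field on $\mathbb{Z}^d$ with $0<\mathbb{P}(V(0)=0)<1$. Another is the \emph{Poissonian potential} $V(x)=\sum_iW(x-y_i)$, where $\{y_i\}$ is a Poisson process on $\mathbb{R}^d$ of intensity $\nu>0$, and $W\geq0$ has compact support and $\int W>0$. The value $+\infty$ corresponds to hard obstacles.

Set
$$U(t):={\sf E}_0\,e^{-\int_0^tV(X_s)\,ds},\quad\overline{U}(t):=\mathbb{E}\,U(t),\quad G:=\int_0^\infty U(s)\,ds,\quad p:=\frac{d}{d+\alpha}.$$
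Thus $G$ is the mean lifetime of the particle in the given medium. It is finite a.s.\ by Lemma~\ref{L:annealed} below. The event $\{G>0\}$ has positive probability by (\ref{medium}), and has probability one if $V$ is locally bounded.

\begin{Thm}\label{T:as}
Under the above assumptions there is a constant $C$ such that, a.s.\ on the event $\{G>0\}$, for all large $t$,
$$t^{-C}\,\overline{U}(pt)^{1/p}\leq U(t)\leq t^{C}\,\overline{U}(pt)^{1/p}.$$
\end{Thm}

Hence every result on $\ln\overline{U}$ transfers to $\ln U$. For instance, let $X$ be isotropic $\alpha$-stable, $0<\alpha<2$, and let $V$ be a Poissonian potential with bounded $W$. The theorem of Donsker and Varadhan \cite{DV} states that
$$\lim_{t\to\infty}t^{-p}\ln\overline{U}(t)=-\chi(\nu),\qquad\chi(\nu):=\frac{d+\alpha}{\alpha}\,\nu^{1-p}\left(\frac{\alpha\lambda_*}{d}\right)^{p},$$
where $\lambda_*$ is the infimum of the principal Dirichlet eigenvalue of $X$ over open sets of unit volume. Since $p^{p-1}\chi(\nu)=\chi(\nu/p)$, we obtain the following answer to the problem described in the Introduction.

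\begin{Cor}\label{C:stable}
For this process and potential, almost surely,
$$\lim_{t\to\infty}t^{-d/(d+\alpha)}\ln U(t)=-\chi\left(\frac{d+\alpha}{d}\,\nu\right).$$
\end{Cor}

The lower bound in Corollary~\ref{C:stable} comes from one jump into a region free of obstacles, as in \cite{KPP} and \cite{CW}. The matching upper bound is the new part.

To state the finer results we need more notation. For a closed set $D$ put
$$T^D_sf(x):={\sf E}_x\left[e^{-\int_0^sV(X_u)\,du}f(X_s);\ X_u\in D\mbox{ for all }u\leq s\right],\qquad Y_D(s):=\int_DT^D_s1(x)\,dx,$$
and write $T_s$ when $D=\mathcal{X}$. Fix $A>0$ and set
$$L:=\lceil t^{2A}\rceil,\qquad Q_k:=Lk+[-L/2+R,\,L/2-R]^d,\quad k\in\mathbb{Z}^d.$$
With $v_d$ the volume of the unit ball of $\mathbb{R}^d$, the normalizing factor is
\begin{equation}\label{a}
a(t):=\kappa\left(\Gamma(1-p)\,v_d\,L^{-d}\,\mathbb{E}\left[Y_{Q_0}(t)^p\right]\right)^{1/p}.
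\end{equation}
Let $S$ be a positive stable variable with Laplace transform $e^{-\theta^p}$, independent of $V$.

\begin{Thm}\label{T:law}
If $A$ is large enough, then $U(t)/a(t)$ converges in distribution to $GS$, as $t\to\infty$. More precisely, for every bounded measurable function $\Psi$ of the medium and every $\theta\geq0$,
$$\mathbb{E}\left[\Psi\,e^{-\theta U(t)/a(t)}\right]\to\mathbb{E}\left[\Psi\,e^{-(\theta G)^p}\right].$$
\end{Thm}

Theorems~\ref{T:as} and \ref{T:law} together imply that $a(t)=t^{O(1)}\,\overline{U}(pt)^{1/p}$.

For an event $\Omega$ concerning the path on $[0,t]$, call ${\sf E}_0[e^{-\int_0^tV(X_s)\,ds};\Omega]$ its \emph{weight}. Dividing weights by $U(t)$ gives the law ${\sf P}^V_t$ of the path conditioned to survive. Let $\sigma$ be the exit time from $Q_0$. For $|k|\geq t$, let $\Omega_k$ be the event that $\sigma\leq t$ and the path stays in $Q_k$ during $[\sigma,t]$. Recall that the Poisson--Dirichlet law ${\rm PD}(p)$ is the law of the ranked points of a Poisson process on $(0,\infty)$ with intensity proportional to $y^{-1-p}\,dy$, divided by their sum \cite{PY}.

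\begin{Thm}\label{T:path}
Let $A$ be large enough. Under $\mathbb{P}(\,\cdot\,|\,G>0)$, the numbers ${\sf P}^V_t(\Omega_k)$, $|k|\geq t$, arranged in decreasing order, converge in distribution in the space of summable sequences to ${\rm PD}(p)$. In particular, their sum tends to one in probability. Moreover, for each $s>0$,
$${\sf P}^V_t(\sigma\leq s)\to\frac1G\int_0^sU(u)\,du\quad\mbox{in probability}.$$
\end{Thm}

\begin{Rm}
In contrast to the simple random walk \cite{DX}, no single island carries the whole mass. Two independent surviving paths in the same medium end in the same cube $Q_k$ with mean probability tending to $1-p=\alpha/(d+\alpha)$. This holds also for $\alpha>2$, when the free particle is diffusive. The factor $G$ is the Laplace transform of $U$ at zero, and plays the part of the renewal constant in \cite{Bul}. The factor $S$ is produced by the remote medium, which is absent in that model.
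\end{Rm}

\section{Proofs of the Theorems}\label{s:proof}

\emph{Lemmas~\ref{L:step}--\ref{L:paths} hold for every fixed potential $V\geq0$. Together with Lemmas~\ref{L:annealed} and \ref{L:b} they give Theorem~\ref{T:as}. Lemmas~\ref{L:a}--\ref{L:convolution} then lead to Theorems~\ref{T:law} and \ref{T:path}.}

\vskip0.1cm

The positive constants $c$ and $C$ may change from line to line, and depend only on the laws of $X$ and $V$. Put
$$\varphi(x):=(1+|x|)^{-d-\alpha},\qquad\eta:=\min(\alpha,1)/2,$$
so that $\int\varphi(x)|x|^\eta\,dx<\infty$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\mathcal{X})$ and the corresponding operator norm. For a non-negative kernel $H$, let $\|H\|_1$ be the larger of $\sup_x\int H(x,y)\,dy$ and $\sup_y\int H(x,y)\,dx$, and let $\|H\|_\varphi:=\sup_{x,y}H(x,y)/\varphi(x-y)$. Clearly $\|H\|\leq\|H\|_1\leq C\|H\|_\varphi$. Among $r$ steps leading from $x$ to $y$, one has length at least $|x-y|/r$. Therefore
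\begin{equation}\label{product}
\|H_1\cdots H_r\|_\varphi\leq Cr^{d+\alpha}\sum_{i=1}^r\|H_i\|_\varphi\prod_{j\neq i}\|H_j\|_1.
\end{equation}

We begin with one step of the free process, of duration $h\in[1,2]$. Let $\rho$ be the sum of $\sup_{s\leq h}|X^0_s|$ and the lengths of all jumps of $X^1$ on $[0,h]$. Let $\zeta$ be the same sum with the longest jump of $X^1$ omitted.

\begin{Lm}\label{L:step}
One has ${\sf E}_0\rho^\eta\leq C$, and the density of $X_h$ under ${\sf P}_0$ is at most $C\varphi$. For $M\geq1$, the density of $X_h$ on the event $\{\zeta>M\}$ is at most $CM^{-\eta}\varphi(y)$ at points $|y|>M$.
\end{Lm}
{\sc Proof.}
Since $X^0$ has bounded jumps, $\sup_{s\leq2}|X^0_s|$ has all exponential moments. The bound on ${\sf E}_0\rho^\eta$ follows from the subadditivity of $x^\eta$. Splitting $[0,h]$ in halves shows that the density of $X^0_h$ at $x$ is at most $C\,{\sf P}_0(|X^0_{h/2}|\geq|x|/2)\leq Ce^{-|x|}$.

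Condition on the number $N$ of jumps of $X^1$, and denote them by $\xi_1,\ldots,\xi_N$. If $X_h=y$, the longest of the vectors $X^0_h,\xi_1,\ldots,\xi_N$ has length at least $|y|/(N+1)$. The case in which it is $X^0_h$ contributes to the density at most
$$Ce^{-|y|/(N+1)}\leq C(N+1)^{d+\alpha+1}\varphi(y)/(1+|y|).$$
The case in which it is $\xi_i$ contributes at most $C(N+1)^{d+\alpha}\varphi(y)$. On $\{\zeta>M\}$ the latter bound is multiplied by the probability that $\sup_{s\leq h}|X^0_s|+\sum_{j\neq i}|\xi_j|>M$, which is at most $C(N+1)M^{-\eta}$. It remains to sum over $i$ and to average over the Poisson variable $N$. $\square$

\vskip0.2cm

By time reversal, the operators $T^D_s$ form a semigroup of self-adjoint contractions. Hence $\|T^D_s\|=e^{-s\lambda(D)}$, $s>0$, for some $\lambda(D)\in[0,\infty]$. For $z\in\mathbb{Z}^d$ and an integer $\ell\geq1$ put
$$I_z:=z+[0,1)^d,\qquad B_z:=z+[-\ell-1,\ell+1]^d,\qquad\lambda_z:=\min\{\lambda(B_z),1\}.$$
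The next lemma collects the spectral facts we need.

\begin{Lm}\label{L:spectral}
For every cube $Q$ and $s>0$,
\begin{equation}\label{Y-lambda}
c\,e^{-(s+2)\lambda(Q)}\leq Y_Q(s)\leq|Q|e^{-s\lambda(Q)},\qquad T^Q_{s+1}1\leq C|Q|^{1/2}e^{-s\lambda(Q)}.
\end{equation}
The function $Y_Q$ is non-increasing, and
\begin{equation}\label{logconvex}
Y_Q(t-s)\leq Y_Q(t)^{1-s/t}|Q|^{s/t},\quad0\leq s<t.
\end{equation}
If $D$ is a union of cells $I_z$ with $\lambda(B_z)\geq\lambda$, then, for $h\in[1,2]$,
\begin{equation}\label{localization}
\|1_DT_h1_D\|\leq e^{-h\lambda}+C\ell^{-\eta}.
\end{equation}
\end{Lm}
{\sc Proof.}
Lemma~\ref{L:step} gives $T^Q_1f\leq C\|f\|1_Q$ for $f\geq0$. Thus $\langle f,T^Q_{s+2}f\rangle\leq C\|f\|^2Y_Q(s)$, which is the first inequality in (\ref{Y-lambda}). Taking $f=T^Q_s1_Q$ gives the third one, and the second is immediate. Inequality (\ref{logconvex}) follows from the spectral theorem and H\"older's inequality.

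To prove (\ref{localization}), let $f\geq0$ vanish outside $D$. Partition $\mathcal{X}$ into half-open cubes of side $\ell$, with a uniformly distributed shift. Any of these cubes which meets $D$ lies in some $B_z$ with $\lambda(B_z)\geq\lambda$. So the paths staying in one cube contribute at most $e^{-h\lambda}\|f\|^2$ to $\langle f,T_hf\rangle$. A given path meets two cubes with probability at most $\min(1,2d\rho/\ell)$ over the shift. By the Cauchy--Schwarz inequality, such paths contribute on average at most
$$\|f\|^2\,{\sf E}_0\min(1,2d\rho/\ell)\leq C\ell^{-\eta}\|f\|^2.\qquad\square$$

\vskip0.2cm

Now we show that powers of a kernel keep its off-diagonal decay, with only a polynomial loss relative to the operator norm.

\begin{Lm}\label{L:powers}
Let $H$ be a symmetric non-negative kernel with $\|H\|_\varphi\leq C'$ and $\|H\|\leq\Lambda$, where $\Lambda\geq e^{-2}$. Then
$$\|H^j\|_\varphi\leq Cn^C\Lambda^j,\quad1\leq j\leq n,$$
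where $C$ depends only on $d$, $\alpha$ and $C'$.
\end{Lm}
{\sc Proof.}
First we bound $\|H^j\|_1$. By symmetry and translation it suffices to bound $\int H^j(x,0)\,dx$. Put $m:=n^{1/\eta}$, $\gamma:=(d+\alpha)/2$ and $g(x):=(1+|x|/m)^\gamma$. The kernel of $gHg^{-1}-H$ is $H(x,y)(g(x)/g(y)-1)$.

In the region $|x|\leq2|y|+m$ we have $g(x)/g(y)\leq2^\gamma$, and $\ln g$ is Lipschitz with constant $\gamma/m$. Hence $|g(x)/g(y)-1|\leq C\min(1,|x-y|/m)$ there, and this part of the kernel has norm at most $Cm^{-\eta}$. In the region $|x|>2|y|+m$ the kernel is at most $C|x|^{-\gamma}m^{-\gamma}/g(y)$. Since $2\gamma>d$, the square of its Hilbert--Schmidt norm is at most $Cm^{-2\gamma}m^{d-2\gamma}m^d=Cm^{-2\alpha}$. Consequently $\|gHg^{-1}\|\leq\Lambda(1+C/n)$. As $\|g\varphi\|\leq C$, we obtain
\begin{equation}\label{L1}
\int H^j(x,0)\,dx\leq\|g^{-1}\|\,\|gHg^{-1}\|^{j-1}\,\|gH(\cdot,0)\|\leq Cm^{d/2}\Lambda^j.
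\end{equation}

Next fix $x$ and $y$, and put $q:=2+2(d+\alpha)/\eta$ and $r:=|x-y|/q$. If $r<n^{2/\eta}$, the required estimate follows from $H^j(x,y)\leq C'\|H^{j-1}\|_1$ and (\ref{L1}). Otherwise write $H=H_1+H_2$, where $H_1$ is the restriction of $H$ to pairs of points at distance at most $r$. Then
$$H^j=H_1^j+\sum_{i=0}^{j-1}H_1^iH_2H^{j-1-i}.$$
Since $H_2\leq Cr^{-d-\alpha}$, by (\ref{L1}) the sum is at most $Cnm^d\Lambda^jr^{-d-\alpha}$.

The term $H_1^j(x,y)$ vanishes unless $j\geq q>2$. Let $e^\theta:=r^{\eta/2}$ and $f(u):=e^{\theta|u-y|/r}$. For $|u-u'|\leq r$, convexity gives $|f(u)/f(u')-1|\leq e^\theta|u-u'|/r$. Therefore
$$\|fH_1f^{-1}\|\leq\Lambda+Ce^\theta r^{-\eta}\leq\Lambda(1+C/n).$$
Moreover, $f\leq e^\theta$ on the support of $H_1(\cdot,y)$, and $f\geq e^{\theta(q-1)}$ on the support of $H_1(x,\cdot)$. It follows that
$$H_1^j(x,y)\leq\|f^{-1}H_1(x,\cdot)\|\,\|fH_1f^{-1}\|^{j-2}\,\|fH_1(\cdot,y)\|\leq C\Lambda^je^{-\theta(q-2)}=C\Lambda^jr^{-d-\alpha}.$$
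This proves the lemma. $\square$

\vskip0.2cm

We turn to the principle of a single big jump. Let $t\geq2$, $n:=\lfloor t\rfloor$ and $h:=t/n$, and divide $[0,t]$ into $n$ steps of duration $h$. Consider the cells $I_z$ containing the points $X_h,X_{2h},\ldots,X_{nh}$. The \emph{best site} of the path is the $z$ which minimizes $\lambda_z$ among them, the earliest being taken in case of a tie. Given $M\geq1$, call a step \emph{long} if its value of $\rho$ exceeds $M$. Call the path \emph{regular} if it has exactly one long step and $\zeta\leq M$ for that step.

\begin{Lm}\label{L:paths}
There is a constant $C_0$ such that the following holds for all $V$, $t\geq2$, $\ell\geq t^{1/\eta}$ and $M\geq1$. The paths with best site $z$ have weight at most $t^{C_0}\varphi(z)e^{-t\lambda_z}$. In particular,
\begin{equation}\label{upper}
U(t)\leq t^{C_0}\sum_{z\in\mathbb{Z}^d}\varphi(z)e^{-t\lambda_z}.
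\end{equation}
If $|z|\geq3tM+d$, the irregular paths with best site $z$ have weight at most $t^{C_0}M^{-\eta}\varphi(z)e^{-t\lambda_z}$.
\end{Lm}
{\sc Proof.}
Let $D$ be the union of the cells $I_{z'}$ with $\lambda_{z'}\geq\lambda_z$, and let $H$ be a symmetric version of the kernel of $1_DT_h1_D$. By Lemma~\ref{L:step} we may assume that $\|H\|_\varphi\leq C$. By (\ref{localization}), $\|H\|\leq e^{-h\lambda_z}(1+C/n)$. Lemma~\ref{L:powers} thus gives
\begin{equation}\label{Hj}
\|H^j\|_\varphi\leq t^Ce^{-jh\lambda_z},\quad1\leq j\leq n.
\end{equation}
For a path with best site $z$, the points $X_h,\ldots,X_{nh}$ lie in $D$, and $X_{jh}\in I_z$ for some $j$. Bound the first step by the kernel $\Phi(x,y):=C\varphi(x-y)$. The weight corresponding to a given $j$ is then at most
\begin{equation}\label{weight}
\int_{I_z}(\Phi H^{j-1})(0,x)\,(H^{n-j}1)(x)\,dx\leq C\varphi(z)\,\|\Phi H^{j-1}\|_\varphi\,\|H^{n-j}\|_1.
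\end{equation}
The first assertion follows from (\ref{product}) and (\ref{Hj}) by summing over $j$.

Let $F$ be the transition kernel of the free process on the event that the step is long. Let $F'$ be this kernel on the event that $\zeta>M$ and the displacement exceeds $M$. Both are translation invariant, and Lemma~\ref{L:step} gives
$$\|F\|_\varphi\leq C,\qquad\|F\|_1\leq CM^{-\eta},\qquad\|F'\|_\varphi\leq CM^{-\eta}.$$
Suppose that $|z|\geq3tM+d$. Steps which are not long cover a total distance of at most $nM$. So an irregular path either has two long steps, or has among its first $j$ steps one with $\zeta>M$ and displacement greater than $M$. Accordingly, on the left-hand side of (\ref{weight}) we replace two of the $n$ one-step kernels by $F$, or one of them by $F'$. There are at most $2n^3$ choices of $j$ and of these positions. Each resulting product consists of a bounded number of factors $\Phi$, $F$, $F'$ and powers of $H$.

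A factor $F'$ yields $CM^{-\eta}$ in either norm. A factor $F$ placed after step $j$ is estimated in the norm $\|\cdot\|_1$ and yields $CM^{-\eta}$. If both factors $F$ are among the first $j$ steps, every term of (\ref{product}) contains $\|F\|_1$ at least once. The powers of $H$ have total exponent at least $n-3$, so by (\ref{Hj}) they contribute at most $t^Ce^{-t\lambda_z}$. This proves the second assertion. $\square$

\vskip0.2cm

From now on the medium is random. A crude bound on the annealed survival probability will suffice.

\begin{Lm}\label{L:annealed}
For large $t$ one has $\overline{U}(t)\leq e^{-ct^p}$. In particular, $\mathbb{E}\,G<\infty$.
\end{Lm}
{\sc Proof.}
Put $\tau_1:=0$. Let $\tau_{i+1}$ be the first integer time after $\tau_i$ at which $X$ is at distance greater than $R+2$ from each of $X_{\tau_1},\ldots,X_{\tau_i}$. By (\ref{tails}), the density of $X_1$ is at least $c\varphi(y)$ for large $|y|$. While fewer than $m$ points have been selected, the forbidden set has measure at most $Cm$. Hence each unit step produces a new point with conditional probability at least $cm^{-\alpha/d}$. Take $m:=\lfloor c't^p\rfloor$ with $c'$ small. The Chernoff bound for the binomial law then gives ${\sf P}_0(\tau_m>t-1)\leq e^{-m}$.

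On $\{\tau_m\leq t-1\}$, keep in $\int_0^tV(X_s)\,ds$ only the parts of the intervals $[\tau_i,\tau_i+1]$, $i\leq m$, which precede the exit from the unit ball around $X_{\tau_i}$. These balls are at distances greater than $R$ from each other. So the average over $V$ is at most $\psi_1\cdots\psi_m$, where $\psi_i\in[0,1]$ is a fixed function of the increments of $X$ on $[\tau_i,\tau_i+1]$. The $\psi_i$ are i.i.d.\ by the strong Markov property, and ${\sf E}_0\psi_1<1$ by (\ref{medium}). Thus $\overline{U}(t)\leq e^{-m}+({\sf E}_0\psi_1)^m$. $\square$

\vskip0.2cm

For the rest of the paper set
$$\ell:=\lceil t^{1/\eta}\rceil,\qquad b:=\left(\mathbb{E}\,e^{-pt\lambda_0}\right)^{1/p},\qquad\delta:=\frac{\eta}{2(d+\eta)},\qquad\varepsilon:=t^{-\delta}.$$
The next lemma shows that islands at polynomial distance are irrelevant, and compares $b$ with $\overline{U}$.

\begin{Lm}\label{L:b}
For every $K>0$, uniformly over cubes $Q$ with $|Q|\leq t^K$,
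\begin{equation}\label{rare}
e^{-\varepsilon t}=o(t^{-K}b),\qquad\mathbb{P}\left(\lambda(Q)\leq\sqrt\varepsilon\right)=o(t^{-K}),\quad t\to\infty.
\end{equation}
For large $t$ and $s\in[pt/2,t]$,
\begin{equation}\label{b-annealed}
t^{-C}\,\overline{U}(s)\leq\mathbb{E}\,e^{-s\lambda_0}\leq t^C\,\overline{U}(s).
\end{equation}
\end{Lm}
{\sc Proof.}
Let $r:=\lceil t^{1/(d+\eta)}\rceil$. Apply (\ref{localization}) to the zero potential, with $D=\mathcal{X}$ and $r$ in place of $\ell$. The free semigroup has norm one, so $\lambda([-r-1,r+1]^d)\leq Cr^{-\eta}$ whenever $V$ vanishes on this cube. By (\ref{medium}),
\begin{equation}\label{b-lower}
b^p\geq\mathbb{E}\,e^{-t\lambda_0}\geq e^{-Cr^d-Ctr^{-\eta}}\geq e^{-Ct^{1-2\delta}}.
\end{equation}
This gives the first relation in (\ref{rare}). By (\ref{Y-lambda}) and stationarity,
\begin{equation}\label{lambda-annealed}
\mathbb{E}\,e^{-(s+2)\lambda(Q)}\leq C\,\mathbb{E}\,Y_Q(s)\leq C|Q|\,\overline{U}(s).
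\end{equation}
Take $s=\varepsilon^{-1/2}$. Markov's inequality and Lemma~\ref{L:annealed} give the second relation in (\ref{rare}).

The left inequality in (\ref{b-annealed}) follows by averaging (\ref{upper}) at time $s$. Finally, (\ref{lambda-annealed}) gives $\mathbb{E}\,e^{-s\lambda_0}\leq e^{-s}+C\ell^d\,\overline{U}(s)$. By (\ref{b-lower}), the term $e^{-s}$ is at most half of the left-hand side. $\square$

\vskip0.2cm

Two formulas will be used repeatedly. Since $\sum_z\min(1,y\varphi(z))\leq Cy^p$ for all $y\geq0$, for any $\mathcal{Z}\subset\mathbb{Z}^d$ and $x>0$ we have
\begin{equation}\label{tail-sum}
\mathbb{P}\Big(\sum_{z\in\mathcal{Z}}\varphi(z)e^{-t\lambda_z}>x\Big)\leq\sum_{z\in\mathcal{Z}}\mathbb{E}\min\left(1,\frac{\varphi(z)e^{-t\lambda_0}}{x}\right)\leq C\left(\frac bx\right)^p.
\end{equation}
Next, let $B\ni0$ and $Q$ be cubes whose distance exceeds the bound on the jumps of $X^0$. Consider the paths which stay in $B$ before some time $s\leq t$ and in $Q$ during $[s,t]$. By the compensation formula for the jumps of $X^1$, their weight equals
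\begin{equation}\label{jump}
\int_0^tds\int_BT^B_s(0,dx)\int_QJ(y-x)\,T^Q_{t-s}1(y)\,dy.
\end{equation}

\noindent\emph{Proof of Theorem~\ref{T:as}.}
First let $t$ run through the integers. Use (\ref{upper}), (\ref{tail-sum}) with $x=t^{2/p}b$, and the Borel--Cantelli lemma. They show that a.s.\ $U(t)\leq t^{C_0+2/p}b$ for large $t$.

For the lower bound put $x:=b\,(t\ell^d)^{-1/p}$. The variables $\lambda_z$, $z\in4\ell\mathbb{Z}^d\setminus\{0\}$, are i.i.d.\ for large $t$. For every $y\geq0$, at least $c\ell^{-d}y^p-1$ of these $z$ satisfy $|z|^{d+\alpha}\leq y$. So the independent events $\{|z|^{-d-\alpha}e^{-t\lambda_z}\geq x\}$ have probabilities summing to at least $ct-1$. Hence a.s., for all large $t$, one of them occurs. For the corresponding $z$ we have $\lambda_z<1$, because $x>e^{-t}$ by (\ref{rare}). Thus $Y_{B_z}(t)\geq ce^{-t\lambda_z}$ by (\ref{Y-lambda}).

On $\{G>0\}$ there is a cube $B\ni0$, not depending on $t$, such that $g:=\int_0^1T^B_s1(0)\,ds>0$. Apply (\ref{jump}) with $Q=B_z$, keeping only $s\leq1$. For large $t$ it gives
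$$U(t)\geq cg\,|z|^{-d-\alpha}Y_{B_z}(t)\geq cgx.$$
By (\ref{b-annealed}), the theorem holds along the integers.

Both $U$ and $\overline{U}$ are non-increasing. Since $\lambda_0\leq1$, (\ref{b-annealed}) also gives $\overline{U}(pt)\geq t^{-C}\,\overline{U}(p(t-1))$. This extends the result to all real $t$. $\square$

\vskip0.2cm

We pass to the limit laws and write $a=a(t)$. It matters in the next lemma that the exponent does not depend on the size of the cubes $Q_k$.

\begin{Lm}\label{L:a}
There is a constant $C_1$ such that, for each $A\geq1/\eta$, one has $a\geq t^{-C_1}b$ for large $t$.
\end{Lm}
{\sc Proof.}
The cube $Q_0$ contains $m\geq c(L/\ell)^d$ cubes $B_z$ with $z\in4\ell\mathbb{Z}^d$. Put $E_z:=\{e^{-pt\lambda_z}>b^p/2\}$. These events are independent, and $\mathbb{E}[e^{-pt\lambda_z};E_z]\geq b^p/2$. By (\ref{rare}), for large $t$ we have $\lambda_z\leq\varepsilon$ on $E_z$, and therefore $m\,\mathbb{P}(E_z)\leq1/2$. On $E_z$, (\ref{Y-lambda}) gives $Y_{Q_0}(t)\geq Y_{B_z}(t)\geq ce^{-t\lambda_z}$. Sum over the disjoint events that $E_z$ is the only one of the $m$ events to occur. We get $\mathbb{E}[Y_{Q_0}(t)^p]\geq cmb^p$, that is, $a^p\geq c\ell^{-d}b^p$. $\square$

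\vskip0.2cm

Put $C_2:=C_0+C_1+1$, fix any $A>(C_2+1)/\eta$, and let $M:=t^A$. Thus $L=\lceil M^2\rceil$. Denote by $U_k$ the weight of $\Omega_k$. Sums over $k$ are taken over $|k|\geq t$. We show that the disjoint events $\Omega_k$ carry almost all the weight.

\begin{Lm}\label{L:negligible}
As $t\to\infty$, one has $\left(U(t)-\sum_kU_k\right)/a\to0$ in probability.
\end{Lm}
{\sc Proof.}
Call $z\in\mathbb{Z}^d$ \emph{inner} if $z\in Lk+[-L/2+5tM,\,L/2-5tM]^d$ for some $|k|\geq t$. Consider a regular path whose best site is such a point. After the removal of its longest jump, the path stays within distance $nM$ of the origin. So the path lies in $Q_0$ before that jump, and within distance $2nM+\sqrt d$ of $z$ after it. For large $t$ it therefore belongs to $\Omega_k$.

Let $\mathcal{Z}$ be the set of points which are not inner. Lemma~\ref{L:paths} now gives
$$0\leq U(t)-\sum_kU_k\leq t^{C_0}M^{-\eta}\sum_{z\in\mathbb{Z}^d}\varphi(z)e^{-t\lambda_z}+t^{C_0}\sum_{z\in\mathcal{Z}}\varphi(z)e^{-t\lambda_z}.$$
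By (\ref{tail-sum}), the first sum divided by $b$ is bounded in probability. As $A\eta>C_0+C_1$, the first term is $o(a)$ in probability.

Put $x:=t^{-C_2}b$, so that $t^{C_0}x\leq a/t$. It remains to check that the middle expression in (\ref{tail-sum}) tends to zero for these $\mathcal{Z}$ and $x$. We split it according to the cubes $Lk+[-L/2,L/2)^d$. Those with $|k|<t$ contribute at most
$$C(tL)^d\left(\mathbb{P}(\lambda_0\leq\varepsilon)+e^{-\varepsilon t}/x\right),$$
which tends to zero by (\ref{rare}). In each of the other cubes $\varphi$ varies by a bounded factor, and $\mathcal{Z}$ contains a fraction at most $CtM/L$ of the integer points. These cubes contribute at most
$$C\,\frac{tM}{L}\left(\frac bx\right)^p\leq Ct^{1+pC_2-A}\to0.\qquad\square$$

\vskip0.2cm

Introduce the independent random variables
$$w_k:=\kappa|Lk|^{-d-\alpha}\,Y_{Q_k}(t)/a,\quad|k|\geq t.$$
Their limit is determined by the power law (\ref{tails}) alone.

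\begin{Lm}\label{L:Poisson}
The variables $w_k$, arranged in decreasing order, converge in distribution in the space of summable sequences. The limit is the ranked sequence of points of a Poisson process with mean number $y^{-p}/\Gamma(1-p)$ of points in $(y,\infty)$. In particular, $\sum_kw_k$ converges in distribution to $S$.
\end{Lm}
{\sc Proof.}
The variable $w_k$ is distributed as $|k|^{-d-\alpha}Z$, where $Z:=\kappa L^{-d-\alpha}Y_{Q_0}(t)/a$. Definition (\ref{a}) means that $v_d\,\mathbb{E}Z^p=1/\Gamma(1-p)$. By (\ref{Y-lambda}), (\ref{rare}) and Lemma~\ref{L:a}, we have $\mathbb{P}(Z>1/t)=o(t^{-K})$ for every $K$. Hence, for all $y>0$ and $K>0$,
\begin{equation}\label{null}
\max_k\mathbb{P}(w_k>y)\to0,\qquad\mathbb{E}[Z^p;\,Z\leq t^K]\to0.
\end{equation}
Let $\mathcal{N}(r)$ be the number of $k\in\mathbb{Z}^d$ with $t\leq|k|<r$. Then $\mathcal{N}(r)\leq Cr^d$ for all $r$, and $\mathcal{N}(r)\sim v_dr^d$ uniformly in $r\geq t^2$. In view of (\ref{null}),
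$$\sum_k\mathbb{P}(w_k>y)=\mathbb{E}\,\mathcal{N}\left((Z/y)^{1/(d+\alpha)}\right)\to\frac{y^{-p}}{\Gamma(1-p)}.$$
The Poisson limit theorem for independent, uniformly negligible points gives convergence of the point processes on $(0,\infty]$ (see, e.g., \cite{Resnick}). Small points are negligible, because
$$\sum_k\mathbb{E}[w_k;\,w_k\leq y]\leq y\sum_k\mathbb{E}\min(1,w_k/y)\leq Cy^{1-p}.$$
Finally, the sum of the limiting points has Laplace exponent
$$\frac{p}{\Gamma(1-p)}\int_0^\infty(1-e^{-\theta y})y^{-1-p}\,dy=\theta^p.\qquad\square$$

\vskip0.2cm

The last lemma evaluates the convolution in (\ref{jump}). For $s_0\in(0,\infty]$, let $U_k(s_0)$ be the weight of $\Omega_k\cap\{\sigma\leq s_0\}$, and put $G(s_0):=\int_0^{s_0}U(s)\,ds$.

\begin{Lm}\label{L:convolution}
For each $s_0\in(0,\infty]$, as $t\to\infty$,
$$\sum_k\left|U_k(s_0)/a-G(s_0)w_k\right|\to0\quad\mbox{in probability}.$$
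\end{Lm}
{\sc Proof.}
Put $U^0(s):=T^{Q_0}_s1(0)$ and $s_1:=\min(s_0,t)$. By (\ref{tails}), $J(y-x)\sim\kappa|Lk|^{-d-\alpha}$ uniformly in $x\in Q_0$, $y\in Q_k$ and $|k|\geq t$. Formula (\ref{jump}) thus gives, uniformly in $k$ and $V$,
$$U_k(s_0)=(1+o(1))\,\kappa|Lk|^{-d-\alpha}\int_0^{s_1}U^0(s)\,Y_{Q_k}(t-s)\,ds.$$
Monotonicity, (\ref{logconvex}) and $|Q_k|\leq L^d$ imply that
$$Y_{Q_k}(t)\leq Y_{Q_k}(t-s)\leq e^{\varepsilon s}\max\left\{Y_{Q_k}(t),\,L^de^{-\varepsilon t}\right\}.$$
By (\ref{rare}) and Lemma~\ref{L:a}, $\sum_k|Lk|^{-d-\alpha}L^de^{-\varepsilon t}=o(a)$. By Lemma~\ref{L:Poisson}, $\sum_kw_k$ is bounded in probability. So it suffices to show that both
$$\int_0^{s_1}U^0(s)\,ds\quad\mbox{and}\quad\int_0^{s_1}U^0(s)e^{\varepsilon s}\,ds$$
converge in probability to $G(s_0)$.

We have $U^0(s)\leq U(s)$, and $U^0(s)\to U(s)$ because $Q_0$ increases to $\mathcal{X}$. Since $G<\infty$, dominated convergence shows that the integrals over $s\leq1/\varepsilon$ tend to $G(s_0)$ a.s. By (\ref{rare}), $\lambda(Q_0)>\sqrt\varepsilon$ with probability tending to one. On this event, (\ref{Y-lambda}) bounds the integrals over $s>1/\varepsilon$ by
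$$CL^{d/2}\int_{1/\varepsilon}^\infty e^{-(s-1)\sqrt\varepsilon+\varepsilon s}\,ds\leq CL^{d/2}\varepsilon^{-1/2}e^{-1/(2\sqrt\varepsilon)}\to0.\qquad\square$$

\vskip0.2cm

\noindent\emph{Proof of Theorems~\ref{T:law} and \ref{T:path}.}
Lemmas~\ref{L:negligible} and \ref{L:convolution} give
\begin{equation}\label{final}
\frac{U(t)}{a}-G\sum_kw_k\to0\quad\mbox{in probability}.
\end{equation}
For large $t$, the family $(w_k)$ is independent of the restriction of $V$ to any fixed bounded set. Every measurable function of the medium is a limit in probability of functions of such restrictions. Hence the convergence in Lemma~\ref{L:Poisson} holds jointly with $(\Psi,G)$, and the limit is independent of $(\Psi,G)$. Together with (\ref{final}), this proves Theorem~\ref{T:law}.

In particular, Lemma~\ref{L:Poisson} remains valid under $\mathbb{P}(\,\cdot\,|\,G>0)$. Under this law $G\sum_kw_k$ is bounded away from zero in probability. By (\ref{final}) and Lemma~\ref{L:convolution} with $s_0=\infty$,
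$$\sum_k\left|{\sf P}^V_t(\Omega_k)-\frac{w_k}{\sum_jw_j}\right|\to0\quad\mbox{in probability}.$$
The ranked ratios $w_k/\sum_jw_j$ converge to ${\rm PD}(p)$ by Lemma~\ref{L:Poisson}. Finally, by Lemma~\ref{L:negligible}, ${\sf P}^V_t(\sigma\leq s)$ differs from $\sum_kU_k(s)/U(t)$ by a quantity tending to zero in probability. This ratio converges in probability to $G(s)/G$ by Lemma~\ref{L:convolution} and (\ref{final}). Theorem~\ref{T:path} follows. $\square$

\end{document}
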